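\documentclass[a4paper,12pt]{report}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[small]{titlesec}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{res}[thm]{Result}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[chapter]
\newtheorem{cons}[defn]{Construction}
\newtheorem{remark}[defn]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
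\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}

\title{\bf On the Largest Partial Ovoids\\ of Hermitian Polar Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Preface}

A \textit{partial ovoid} of a finite classical polar space is a set of pairwise non-collinear points. It is an \textit{ovoid} if it meets every generator. An ovoid of the Hermitian polar space $H(2n,q^2)$, $n\geq2$, would have $q^{2n+1}+1$ points, and J. A. Thas proved in \cite{Thas} that there is none. It is therefore natural to ask for the order of magnitude of the largest partial ovoid. The basic case is the generalized quadrangle $H(4,q^2)$, since an upper bound there carries over to every higher rank.

J. De Beule, A. Klein, K. Metsch and L. Storme showed in \cite{BKMS} that a partial ovoid of $H(4,q^2)$ has at most $q^5-q^4+q^3+1$ points, which is asymptotically the size of an ovoid. The $p$-rank bound of G. E. Moorhouse \cite{Moorhouse} is stronger in high rank, but gives nothing when the characteristic is large compared with the rank. In the other direction, $H(4,q^2)$ has partial ovoids of size $q^4+1$ for $q=3^h$ \cite{MPS} and $q=2^h$ \cite{CDPS}. For a prime $q\geq5$, the largest examples listed in \cite{CDPS} have about $2q^3$ points. The problem of improving the upper bounds is posed by V. Smaldore in \cite[Chapter 3]{Smaldore}. We prove the following.

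\begin{main}\label{upper}
Let $q$ be a power of the prime $p$ and let $n\geq2$. A partial ovoid of $H(2n,q^2)$ has at most $20000\,q^{2n+1}/p$ points.
\end{main}

For $q=p$ this lowers the exponent by one, and the new exponent is the correct one. For an odd prime $p$, let $d_p$ be the least positive integer such that $-d_p$ is a non-square modulo $p$. In particular $d_p=1$ if $p\equiv3\pmod4$.

\begin{main}\label{order}
Let $p$ be an odd prime and let $n\geq3$. Put $d=1$ if $n$ is odd and $d=d_p$ if $n$ is even. A largest partial ovoid $\cO$ of $H(n,p^2)$ satisfies
$$\frac{p^n}{(2n-2)^{n-1}\sqrt d}\leq|\cO|\leq20000\,p^n.$$
\end{main}

The lower bound is elementary, and nearly all the work goes into the upper bound. We have not tried to optimize the constant. Theorem \ref{upper} improves on \cite{BKMS} only in large characteristic, and we do not determine the order of magnitude when $q$ is not a prime. Table \ref{tab} compares the bounds collected in \cite{CDPS} with the new ones, printed in bold.

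\begin{table}[h!]
\centering\footnotesize
\begin{tabular}{|c|c|c|}
\hline
 & lower bound & upper bound\\ \hline
$H(4,p^2)$ & $2p^3+p^2+1$ & $p^5-p^4+p^3+1$\\
 & {\boldmath $p^4/(6^3\sqrt{d_p})$} & {\boldmath $20000\,p^4$}\\ \hline
$H(6,p^2)$ & $p^4+p^3+1$ & $p^7-p^6+p^5-p^3+2$\\
 & {\boldmath $p^6/(10^5\sqrt{d_p})$} & {\boldmath $20000\,p^6$}\\ \hline
$H(8,p^2)$ & $p^5+1$ & $p^9-p^8+p^7-p^5-p^3+p^2+1$\\
 & {\boldmath $p^8/(14^7\sqrt{d_p})$} & {\boldmath $20000\,p^8$}\\ \hline
\end{tabular}
\caption{\footnotesize Bounds for the largest partial ovoid, $p\geq5$ prime.}\label{tab}
\end{table}

The proof views a partial ovoid as a set of pairwise disjoint curves on the surface of lines of the Hermitian threefold, a surface studied by R. Cheng in \cite{Cheng}. Over the complex numbers, Y. Miyaoka \cite{Miyaoka} bounded the number of disjoint rational curves on a surface by an inequality between Chern numbers. Such inequalities fail on our surface. Instead we use Bogomolov's instability \cite{Bogomolov}, in the form given to it in positive characteristic by N. I. Shepherd-Barron \cite{SB} and A. Langer \cite{Langer}. It produces a foliation of small degree tangent to most of the curves, and we then count the singular points of that foliation.

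The material is arranged in four chapters.
\begin{itemize}
\item In Chapter \ref{ch1} we describe the surface and attach two sections of vector bundles, called point fields, to a large partial ovoid.
\item In Chapter \ref{ch2} we study the foliation of a point field and its singular points.
\item In Chapter \ref{ch3} we prove Theorem \ref{upper} for $H(4,q^2)$.
\item In Chapter \ref{ch4} we pass to higher rank, prove Theorem \ref{order}, and bound the size of tangent-sets, a further problem from \cite{Smaldore}.
\end{itemize}
Appendix \ref{apA} states the classical results on curves and surfaces that we use.

\chapter{The surface of lines of $H(4,q^2)$}\label{ch1}

A partial ovoid of $H(4,q^2)$ has at most $q^5+1$ points, so Theorem \ref{upper} holds for $n=2$ and $p<10^4$. In Chapters \ref{ch1}--\ref{ch3} we assume $p>10^4$.

\section{Preliminary results}

Let $\K$ be the algebraic closure of $F_q$ and let $V=\K^5$. If $r$ is a power of $p$, the vector $x^{(r)}$ is obtained by raising the coordinates of $x$ to the $r$-th power. We put $h(x,y)=x\cdot y^{(q)}$, where the dot is the standard bilinear form, and $A^\perp=\{v\mid h(v,A)=0\}$. \textit{Rational} means defined over $F_{q^2}$. A point $P$ of $H(4,q^2)$ is represented by a rational vector with $h(P,P)=0$, which we also call $P$.

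For a vector bundle $\cE$, let $\cE^{(r)}$ be its pull-back under the $r$-th power Frobenius morphism. If $r>1$, it carries a canonical connection $d$, and a subsheaf stable under $d$ is called \textit{horizontal}. For a subbundle of a trivial bundle, $d$ is differentiation of the coordinates.

Let $S$ be the scheme of the $2$-dimensional subspaces $m$ of $V$ on which $h$ vanishes. Let $\cS\subset V\otimes\sO_S$ be the tautological bundle and let $L=-c_1(\cS)$ be the Pl\"ucker class. The \textit{degree} of a divisor class $A$ is $A\cdot L$. The spaces $m^\perp$ form a bundle $\cP\supset\cS$ of rank $3$. It is the annihilator of $\cS^{(q)}$, so it is horizontal and $c_1(\cP)=-qL$. Hence
$$\cM=\cP/\cS\cong\sO_S((1-q)L).$$
A first order deformation $\varphi:m\to V/m$ stays in $S$ if and only if $\varphi(m)\cdot m^{(q)}=0$. Therefore
\begin{equation}\label{tangent}
T_S=\Hom(\cS,\cM)\cong\cS((2-q)L),\qquad \Omega_S\cong\cS((q-1)L).
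\end{equation}

\begin{res}\cite[Introduction]{Cheng}
$S$ is a smooth irreducible projective surface, and
$$K_S=(2q-3)L,\qquad L^2=(q+1)^2(q^2+1),\qquad \sigma:=c_2(\cS)=(q+1)^2(q^2-q+1).$$
\end{res}

The last two formulas are equivalent, by \eqref{tangent}, to the values of $c_1(S)^2$ and $c_2(S)$ given in \cite{Cheng}. Note that $(1-1/q)L^2\leq\sigma\leq L^2$. For a point $P$ of $H(4,q^2)$ we put $C_P=\{m\in S\mid P\in m\}$.

\begin{lem}\label{curves}
The curve $C=C_P$ is a Hermitian curve, with $L|_C=\sO_C(1)$ and $\cS|_C/\langle P\rangle=\sO_C(-1)$. Its tangent bundle is $\Hom(\cS/\langle P\rangle,\cM)$ and its normal bundle is $\cN\cong\sO_C(1-q)$. In particular
$$C\cdot L=q+1,\qquad C^2=1-q^2.$$
If $P$ and $P'$ are not collinear, then $C_P\cap C_{P'}=\emptyset$.
\end{lem}
\begin{proof}
The lines $m\in S$ through $P$ correspond to the isotropic points of the plane $P^\perp/\langle P\rangle$. A tangent vector $\varphi$ of $S$ is tangent to $C$ if and only if $\varphi(P)=0$, so $\cN=\Hom(\langle P\rangle,\cM)$. Finally, a line of $S$ through $P$ and $P'$ forces $h(P,P')=0$.
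\end{proof}

\section{Point fields}

\begin{defn}
Let $r\geq1$ be a power of $p$. A \textit{point field} of \textit{level} $r$ and \textit{class} $Y$ is a section $y$ of $\cS^{(r)}(Y)$ with finitely many zeros. It \textit{fixes} $C_P$ if its restriction to $C_P$ is a multiple of $P^{(r)}$. A \textit{member} of $y$ is the divisor of a non-zero linear combination of its five coordinates.
\end{defn}

The members belong to $|Y|$ and pass through the zeros of $y$. A general member contains no curve of a given finite set.

\begin{lem}\label{fields}
Let $y$ be a point field of level $r$ and class $Y$.
\begin{enumerate}
\item $Y$ is nef and $Y\cdot L\geq r\sigma$.
\item If $y$ does not fix $C_P$, then $Y\cdot C_P\geq r(q+1)$.
\item The sum of the numbers $Y\cdot C_P$ over any set of pairwise disjoint curves fixed by $y$ is at most $Y^2$.
\end{enumerate}
\end{lem}
\begin{proof}
$Y$ is nef because the members have no fixed component. The zero scheme of $y$ has length $c_2(\cS^{(r)}(Y))=r^2\sigma-rY\cdot L+Y^2$. It lies in the intersection of two members without common components, so this length is at most $Y^2$. This proves 1. On a fixed curve $C_P$ the zero scheme cuts out a divisor of degree $Y\cdot C_P$, which proves 3. If $C_P$ is not fixed, then $y$ modulo $P^{(r)}$ is a non-zero section of $\sO_{C_P}(Y-rL)$, which proves 2.
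\end{proof}

\section{Point fields arising from partial ovoids}

Let $\cO$ be a partial ovoid of $H(4,q^2)$ of size $N>4L^2$, and put $D=\sum_{P\in\cO}C_P$. The components of $D$ are pairwise disjoint.

\begin{prop}\label{exist}
There is a point field $y$ of level $q$, spanning a rational subsheaf of $\cS^{(q)}$, whose class $Y$ satisfies
\begin{equation}\label{small}
(q-1)\,Y\cdot L+Y\cdot D\leq3q^2L^2.
\end{equation}
In particular $Y\cdot L\leq4qL^2$.
\end{prop}
\begin{proof}
Let $\cE$ be the kernel of the surjection
$$\cS^{(q)}\longrightarrow\bigoplus_{P\in\cO}\cS^{(q)}|_{C_P}/\langle P^{(q)}\rangle=\sO_D(-qL).$$
It is a bundle of rank $2$ with $c:=c_1(\cE)=-qL-D$ and $c_2(\cE)=q^2\sigma$. By Lemma \ref{curves},
$$\delta:=c^2-4c_2(\cE)=N(q+1)^2+q^2L^2-4q^2\sigma>q^2L^2.$$
Put $\cE_e=\cE^{(p^e)}$. For a saturated line subsheaf $\cA$ of $\cE_e$ let $\rho=2c_1(\cA)-c_1(\cE_e)$. Since $c_2(\cE_e\otimes\cA^{-1})\geq0$, we have $\rho^2\geq p^{2e}\delta$. Result \ref{hodge} then gives
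\begin{equation}\label{far}
(\rho\cdot L)^2\geq p^{2e}\delta L^2>(p^eqL^2)^2.
\end{equation}

We claim that $\rho\cdot L>0$ for some $\cA\subset\cE$. Twist $\cE_e$ by a line bundle so that its first Chern class is $c$, which is possible as $p$ is odd. By Riemann--Roch, the twist has Euler characteristic $2\chi(\sO_S)+(c^2-2c\cdot K_S+p^{2e}\delta)/4$, and this is positive for large $e$. Then the twist or its Serre dual has a non-zero section. This gives an $\cA\subset\cE_e$ with $\rho\cdot L$ bounded below independently of $e$. By \eqref{far}, $\rho\cdot L>0$ if $e$ is large.

Take the least $e$ for which such an $\cA$ exists, and suppose $e\geq1$. By Result \ref{cartier} and minimality, $\cA$ is not horizontal. So $d$ induces a non-zero linear map $\cA\to(\cE_e/\cA)\otimes\Omega_S$, and hence a non-zero map
$$\sO_S(\rho)\longrightarrow\Omega_S\subset V\otimes\sO_S((q-1)L).$$
Then $\rho\cdot L\leq(q-1)L^2$, contradicting \eqref{far}. The claim follows. Two distinct saturated line subsheaves of $\cE$ satisfy $(\rho+\rho')\cdot L\leq0$. Hence $\cA$ is unique, and so it is rational.

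The saturation $\sO_S(-Y)$ of $\cA$ in $\cS^{(q)}$ defines the point field $y$. We have $\cA=\sO_S(-Y-D')$ with $0\leq D'\leq D$, so that $\rho=qL+D-2D'-2Y$. Put
$$B=(q-1)L+D,\qquad \beta=B\cdot L=(q-1)L^2+N(q+1).$$
Then $B\cdot C=0$ for each component $C$ of $D$. Hence $B^2=(q-1)\beta$ and $\rho\cdot B=q\beta-2Y\cdot B\leq q\beta$. Moreover
$$\delta=(q+1)\beta+L^2-4q^2\sigma\geq(q+1)\beta-4q^2L^2.$$
By Result \ref{hodge}, $\rho\cdot B>0$ and $(\rho\cdot B)^2\geq\delta(q-1)\beta$. Therefore
$$q\beta-2Y\cdot B\geq\frac{(\rho\cdot B)^2}{q\beta}\geq\frac{q-1}{q}\,\delta\geq q\beta-\frac{\beta}{q}-4q^2L^2.$$
Since $N\leq q^5+1$, we have $\beta\leq q^3L^2$. Thus $Y\cdot B\leq3q^2L^2$, which is \eqref{small}.
\end{proof}

\begin{cons}\label{cons}
By Result \ref{cartier} we can write $y=y_0^{(q/r)}$, where $y_0$ is a point field of level $r$, and either $r=1$ or the line spanned by $y_0$ is not horizontal. The class $Y_0$ of $y_0$ satisfies $Y_0\cdot L\leq4rL^2$.

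If $r=1$, put $z=y_0$ and $\Delta=0$. If $r>1$, then $\eta=y_0\wedge dy_0$ is a non-zero section of
$$\Omega_S(2Y_0-rL)\cong\cS(2Y_0+(q-1-r)L).$$
Let $\Delta$ be the largest divisor on which $\eta$ vanishes, and let $z$ be the quotient of $\eta$ by the equation of $\Delta$. In both cases $z$ is a point field of level $1$, whose class we denote by $Z$.
\end{cons}

\begin{lem}\label{second}
We have $Z\cdot L\leq8qL^2$. All but at most $11L^2$ components $C$ of $D$ satisfy $Y\cdot C<q^2$ and $C\not\subseteq\Delta$. These components are fixed by $y$, $y_0$ and $z$.
\end{lem}
\begin{proof}
We have $(Z+\Delta)\cdot L\leq(8r+q-1-r)L^2\leq8qL^2$, and both summands are non-negative. So $\Delta$ contains at most $8L^2$ components of $D$. By \eqref{small}, at most $3L^2$ components have $Y\cdot C\geq q^2$. Any other component $C=C_P$ is fixed by $y$ and $y_0$, by Lemma \ref{fields}. If $r>1$, the form $\eta$ vanishes on $T_C$, because $y_0$ has constant direction along $C$. By Lemma \ref{curves} this means that $\eta|_C$, and hence $z|_C$, is a multiple of $P$.
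\end{proof}

\chapter{Straight point fields}\label{ch2}

In this chapter $z$ is any point field of level $1$ and class $Z$. By \eqref{tangent} it is both a twisted $1$-form and a twisted vector field, so it defines a foliation of $S$.

\section{The foliation of a point field}\label{frames}

Near a point $m_0\in S$, choose a frame $e_1,e_2,e_0$ of $\cP$ with $de_i=0$ such that $e_1,e_2$ span $\cS$ at $m_0$. Then $\cS=\langle e_1+ue_0,\,e_2+ve_0\rangle$ for regular functions $u,v$ vanishing at $m_0$. By \eqref{tangent}, $u$ and $v$ are local parameters. In this frame
$$z=(a,\,b,\,au+bv),$$
with $a$ and $b$ coprime. The $1$-form and the vector field are
$$\theta=a\,du+b\,dv,\qquad \partial=b\,\partial_u-a\,\partial_v.$$
They are local expressions of sections of $\Omega_S(Z+(1-q)L)$ and $T_S(Z+(q-2)L)$, respectively. A regular $1$-form that kills $\partial$ is a regular multiple of $\theta$.

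A rational function $f$ with $\partial f=0$ is called a \textit{first integral}. If $z$ fixes $C$, then $\partial$ is tangent to $C$ and not identically zero on it. Hence
\begin{equation}\label{pth}
\text{a first integral restricts to a $p$-th power on every fixed curve,}
\end{equation}
provided that it has no pole along that curve.

Since $\theta(\partial)=0$, the derivative $\partial z$ lies in $\cS$. So $z\wedge\partial z=a\,\partial b-b\,\partial a$ defines a section of $\sO_S(3Z+(q-3)L)$.

\begin{defn}
The point field $z$ is \textit{straight} if $z\wedge\partial z=0$.
\end{defn}

\begin{lem}\label{straight}
If $Z\cdot L\leq8qL^2$ and $z$ fixes more than $25L^2$ curves $C_P$, then $z$ is straight.
\end{lem}
\begin{proof}
The section $z\wedge\partial z$ vanishes on each fixed curve. Each such curve has degree $q+1$, whereas $3Z+(q-3)L$ has degree less than $25qL^2$.
\end{proof}

For the rest of the chapter $z$ is straight. Then $\partial a=\lambda a$ and $\partial b=\lambda b$ for a regular function $\lambda$. The forms $da+\lambda\,dv$ and $db-\lambda\,du$ kill $\partial$, so there are regular functions $\alpha,\alpha'$ with
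\begin{equation}\label{dadb}
da=-\lambda\,dv+\alpha\theta,\qquad db=\lambda\,du+\alpha'\theta.
\end{equation}
Put $\mu=\lambda+a\alpha'-b\alpha$, so that $a\,db-b\,da=\mu\theta$. Taking cross products in the frame $e_1,e_2,e_0$, we get
\begin{equation}\label{kappa}
z\times dz=\kappa\,\theta,\qquad \kappa=(b-u\mu,\;-a-v\mu,\;\mu).
\end{equation}
As $\bigwedge^2\cP=\cP^\vee(-qL)$, this defines a global section $\kappa$ of $\cP^\vee(Z-L)$. It satisfies $\kappa(z)=\kappa(dz)=0$. Its restriction to $\cS$ is $(b,-a)$, which vanishes exactly at the zeros of $z$.

\begin{lem}\label{omega}
There is a section $\omega$ of $\sO_S(K_S)$ such that $\kappa\times d\kappa=\omega\,z\,\theta$.
\end{lem}
\begin{proof}
The first integrals form a proper subfield $\mathbb{F}$ of $\K(S)$ containing $\K(S)^p$. It contains the ratios of the coordinates of $z$, and these are not all $p$-th powers, as $\kappa\neq0$. Since $[\K(S):\K(S)^p]=p^2$, we have $\mathbb{F}=\K(S)^p[t]$ for any $t\in\mathbb{F}$ with $dt\neq0$. Therefore
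\begin{equation}\label{ddt}
df=\frac{df}{dt}\,dt\quad\text{with}\quad\frac{df}{dt}\in\mathbb{F},\qquad\text{for all } f\in\mathbb{F}.
\end{equation}
If $\bar z$ is a multiple of $z$ with coordinates in $\mathbb{F}$, then $\kappa$ is proportional to $\bar z\times d\bar z/dt$. So the ratios of the coordinates of $\kappa$ are first integrals, and $\kappa\times d\kappa$ is a multiple of $\theta$. It is also a multiple of $z$, because $\kappa(z)=0$ and $(d\kappa)(z)=-\kappa(dz)=0$. The factor $\omega$ is regular, since $z\,\theta$ has finitely many zeros. Its class is $(qL+2Z-2L)-Z-(Z+(1-q)L)=K_S$.
\end{proof}

\section{Zeros of a straight point field}

\begin{defn}
A zero $m_0$ of $z$ is \textit{simple} if $\lambda(m_0)\neq0$, and \textit{degenerate} otherwise.
\end{defn}

By \eqref{dadb}, a zero is simple exactly when $a$ and $b$ generate the maximal ideal $\mathfrak m$ of $m_0$. By \eqref{kappa}, $\kappa$ vanishes exactly at the degenerate zeros.

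\begin{lem}\label{degenerate}
The field $z$ has at most $Z^2/p^2$ degenerate zeros.
\end{lem}
\begin{proof}
Let $J=(a,b,\lambda)$. By \eqref{dadb},
$$\partial_ua=\alpha a,\qquad\partial_va=\alpha b-\lambda,\qquad\partial_ub=\alpha'a+\lambda,\qquad\partial_vb=\alpha'b,$$
and these lie in $J$. Hence so do $\partial_u\lambda=\partial_u(\alpha b)-\partial_v(\alpha a)$ and $\partial_v\lambda=\partial_u(\alpha'b)-\partial_v(\alpha'a)$. Thus $J$ is stable under all derivations. An element of order $k<p$ has a $k$-th derivative which is a unit. At a degenerate zero $J\subseteq\mathfrak m$, and therefore $J\subseteq\mathfrak m^p$. So two members of $z$ without common components meet there with multiplicity at least $p^2$.
\end{proof}

Now let $m_0$ be a simple zero, so that $\mu$ is a unit. Write $\kappa/\mu=(-U,-W,1)$ and put
$$\xi=u-U=\frac b\mu,\qquad\zeta=v-W=-\frac a\mu,\qquad \frac za=(1,\tau,t).$$

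\begin{lem}\label{simple}
The functions $\xi,\zeta$ are local parameters at $m_0$, and $\tau=-\xi/\zeta$. With $s=\zeta^p$ we have
$$t=\sum_{i\geq0}t_i(s)\,\tau^i,\quad t_i\in s\,\K[[s]],\qquad W=\frac{dt}{d\tau},\qquad\omega=-\zeta^{-3}\,\frac{d^2t}{d\tau^2}.$$
Moreover $\omega\in\mathfrak m^{p-3}$.
\end{lem}
\begin{proof}
The first assertion is clear. The functions $U$ and $W$ are first integrals vanishing at $m_0$. So $\partial\xi=\mu\xi$ and $\partial\zeta=\mu\zeta$, that is, $\partial=\mu(\xi\partial_\xi+\zeta\partial_\zeta)$. It follows that $U$ and $W$ involve only monomials $\xi^i\zeta^{pj-i}=\pm\tau^is^j$ with $j\geq1$. From $\kappa(z)=0$ we get $t=U+\tau W$, which gives the expansion of $t$. From $\kappa(dz)=0$ we get $dt=W\,d\tau$.

The first coordinate of the identity in Lemma \ref{omega} reads $\mu^2\,dW=\omega\,a\,\theta$. Together with $\mu\theta=a^2d\tau$ this gives the formula for $\omega$. Finally, $W\in\mathfrak m^p$ and $a\theta$ has order $2$, so $\omega\in\mathfrak m^{p-3}$.
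\end{proof}

The next lemma plays the role of the Camacho--Sad index formula \cite{CS}.

\begin{lem}\label{index}
Let $C=C_P$ be fixed by $z$ and contain no degenerate zero. Then $\ker\kappa|_C/\langle P\rangle$ is a horizontal line subbundle of $(P^\perp/\langle P\rangle)\otimes\sO_C$, of degree $-(q^2-1+Z\cdot C)$. In particular $Z\cdot C\equiv1\pmod p$. Consequently every fixed curve contains a zero of $z$.
\end{lem}
\begin{proof}
On $C$ the section $\kappa$ is nowhere zero and kills $P$. Its kernel has determinant $-qL-(Z-L)$, which gives the degree. Since $\theta$ vanishes on $T_C$, Lemma \ref{omega} shows that the derivative of $\kappa$ along $C$ is proportional to $\kappa$. So the kernel is horizontal, and its degree is divisible by $p$ by Result \ref{cartier}. A fixed curve without zeros would have $Z\cdot C=0$.
\end{proof}

\chapter{Proof of Theorem \ref{upper} for $H(4,q^2)$}\label{ch3}

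We keep the notation of Proposition \ref{exist} and Construction \ref{cons}. We may assume $N>36L^2$. Let $N_1\geq N-11L^2$ be the number of components of $D$ described in Lemma \ref{second}. By Lemma \ref{straight}, $z$ is straight.

\section{Reduction to the case $r=q=p$}

Suppose that $r=q$, and let $C=C_P$ be one of these $N_1$ curves. Let $X$ be a linear form with $X(P^{(q)})=1$, and put $\bar y=y/X(y)$. Then $\bar y$ is constant on $C$, so $d\bar y|_C$ is a rational section of $\cS^{(q)}\otimes\cN^\vee$. Modulo $P^{(q)}$ it gives a rational section $\psi$ of
$$\sO_C(-q)\otimes\sO_C(q-1)=\sO_C(-1).$$
We have $\psi\neq0$, since $C\not\subseteq\Delta$. As $d\bar y\equiv dy/X(y)$ modulo $P^{(q)}$ on $C$,
\begin{equation}\label{poles}
\text{the divisor of poles of $\psi$ is at most }\dv(y|_C).
\end{equation}

\begin{prop}\label{reduction}
Unless $r=q=p$, we have $N\leq36(q/p)L^2$.
\end{prop}
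\begin{proof}
Let $r=1$. Each of the $N_1$ curves contains a zero of $z$, by Lemma \ref{index}. So $N_1\leq Z^2\leq(Z\cdot L)^2/L^2\leq16L^2$.

Let $1<r\leq q/p$. The line spanned by $z^{(r)}$ is horizontal and the line spanned by $y_0$ is not. So $z^{(r)}\wedge y_0$ is a non-zero section of $\sO_S(rZ+Y_0-rL)$. It vanishes on the $N_1$ curves. Hence $N_1(q+1)\leq(8rq+4r)L^2$ and $N_1\leq8(q/p)L^2$.

Let $r=q>p$. The section $\psi$ has at least $q+1$ poles, so $Y\cdot C\geq q+1$ by \eqref{poles}. With $B=(q-1)L+D$ we have $B^2\geq(q^2-1)N$. Lemma \ref{fields}, Result \ref{hodge} and \eqref{small} give
$$N_1(q+1)\leq Y^2\leq\frac{(Y\cdot B)^2}{B^2}\leq\frac{9q^4(L^2)^2}{(q^2-1)N_1}.$$
Thus $N_1\leq3\sqrt q\,L^2\leq3(q/p)L^2$.
\end{proof}

\section{Good curves}

From now on $r=q=p$. In particular the coordinates of $\bar y$ are first integrals, because $y\wedge dy$ is a multiple of $\theta$.

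\begin{defn}
A component $C$ of $D$ is \textit{good} if $Y\cdot C<q^2$, $C\not\subseteq\Delta$, $Z\cdot C\leq q^2/2$, and $C$ contains no degenerate zero of $z$.
\end{defn}

Let $N_g$ be the number of good curves. We have $Z^2\leq64q^2L^2$. By Lemmas \ref{second}, \ref{fields} and \ref{degenerate},
\begin{equation}\label{bad}
N\leq N_g+(11+128+64)L^2=N_g+203L^2.
\end{equation}
For a good curve $C=C_P$, choose a rational orthonormal basis of $P^\perp/\langle P\rangle$. In the corresponding coordinates $x=(x_0,x_1,x_2)$ the curve has equation $x\cdot x^{(q)}=0$, and $\cP|_C/\langle P\rangle$ is the annihilator of $x^{(q)}$.

\begin{lem}\label{centre}
There is a rational point $w$ of the plane of $C$ such that $\ker\kappa|_C/\langle P\rangle$ is generically spanned by $(x\times w)^{(q)}$. If $w\notin C$, then $z$ has $q+1$ zeros on $C$. If $w\in C$, then $w$ is the only zero of $z$ on $C$.
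\end{lem}
\begin{proof}
By Lemma \ref{index} and Result \ref{cartier}, the line bundle is spanned by $\phi^{(q)}$, where $\phi=(\phi_0,\phi_1,\phi_2)$ consists of sections of a line bundle $\cL$ without common zeros. We have $\phi\cdot x=0$ and
$$q\deg\cL=q^2-1+Z\cdot C,$$
so $\deg\cL\leq3q/2$. Suppose that the $\phi_i$ are linearly independent. By Result \ref{noether}, $\cL=\sO_C(1)$, so $\phi=Ax$ for an invertible matrix $A$. But $x\cdot Ax=0$ makes $A$ alternating of order $3$, and hence singular. So $\phi\cdot w=0$ for a constant vector $w\neq0$, and $\phi$ is proportional to $x\times w$. The point $w$ is unique, since $\phi$ is not constant. The line subsheaves spanned by $y$, $z$ and $\kappa$ are rational, and therefore so is $w$.

Thus $\phi$ is the projection of $C$ from $w$. If $w\notin C$, then $\deg\cL=q+1$ and $Z\cdot C=q+1$. If $w\in C$, then $\deg\cL=q$ and $Z\cdot C=1$. All zeros on $C$ are simple, so $Z\cdot C$ is their number. At a zero we have $\ker\kappa=\cS$, whence $x\cdot w^{(q)}=0$. For a rational point $w\in C$ this forces $x=w$.
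\end{proof}

We call $w$ the \textit{centre} of $C$. We put $\ell=x\cdot w^{(q)}$ and $\Lambda=\dv(\ell)$. If $w\in C$, then $\Lambda=(q+1)w$.

\begin{lem}\label{base}
On a good curve, $\dv(y|_C)\geq\Lambda$.
\end{lem}
\begin{proof}
Put $\bar z=z/X'(z)$, where $X'$ is a linear form with $X'(P)=1$. Then $d\bar z|_C$ is a rational section of $\ker\kappa\otimes\cN^\vee$. Its image in $\cM\otimes\cN^\vee$ is the isomorphism $\cN\cong\Hom(\langle P\rangle,\cM)$ of Lemma \ref{curves}, which has neither zeros nor poles. The identity
$$x\times(x\times w)^{(q)}=\ell\,x^{(q)}$$
shows that the image of $(x\times w)^{(q)}$ in $\cM$ has divisor $\Lambda$. Hence, up to a constant factor,
$$d\bar z|_C\equiv\frac{(x\times w)^{(q)}}{\ell}\pmod P,\qquad\text{whereas}\qquad d\bar y|_C\equiv\psi\,x^{(q)}\pmod{P^{(q)}}.$$
Apply to $\bar z$ a general linear form killing $P$, and to $\bar y$ one killing $P^{(q)}$. We get first integrals $f_1,f_2$ vanishing to order one on $C$. Their differentials along $C$ are $l_1^q/\ell$ and $\psi\,l_2^q$, with $l_1,l_2$ linear forms in $x$. By \eqref{pth} applied to $f_2/f_1$, we have $\psi\ell=f^q$ for some $f\in\K(C)$.

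If $f$ is not constant, then it has at least $q$ poles, by Result \ref{noether}. Then $\psi$ has at least $q^2$ poles, and \eqref{poles} contradicts $Y\cdot C<q^2$. So $\psi$ is a constant multiple of $1/\ell$, and \eqref{poles} gives the assertion.
\end{proof}

\section{The case $\omega\neq0$}

We show that each good curve accounts for about $q^2$ intersections of $\dv(\omega)$ with a member of $z$ or of $y$. If the centre is off the curve, this is immediate from Lemma \ref{simple}. If it is on the curve, there is only one zero, and the Weierstrass gaps of the Hermitian curve force $\omega$ to vanish there to a much higher weighted order.

\begin{lem}\label{gap}
Let $C$ be a good curve whose centre $w$ lies on $C$. Every member of $y$ meets $\dv(\omega)$ at $w$ with multiplicity at least $q^2/3$.
\end{lem}
\begin{proof}
Let $M\subset V$ be the rational line through $P$ corresponding to $w$. Choose a basis $P,P',P''$ of $M^\perp$ with $M=\langle P,P'\rangle$, and linear forms $X_1,X_2,X_0$ on $V$ which restrict to the dual basis. Near $w$ these forms trivialize $\cP$, and the dual frame $e_1,e_2,e_0$ is as in Section \ref{frames}. We use the notation of Lemma \ref{simple}. Thus
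$$\tau=X_2(z)/X_1(z),\qquad t=X_0(z)/X_1(z).$$
These first integrals vanish on $C$. So $C$ has local equation $\xi=0$, and $t_0=0$.

On $C$ we have $\ker\kappa\subset M^\perp$. The map $m\mapsto\ker\kappa(m)/\langle P\rangle$ from $C$ to the projective line $M^\perp/\langle P\rangle$ has degree $q^2$, and it is given by the function $W|_C=t_1$. It takes the value $M/\langle P\rangle$ only if $M\subset m^\perp$, that is, only at $w$. Hence $t_1$ has order $q^2$ in $\zeta$. Writing $\ord$ for the order in $s$, we have $\ord t_1=q$.

At a point $m\neq w$ of $C$ the functions $\tau$ and $t$ are regular. Moreover $dt\neq0$ at $m$, since $\ker\kappa(m)\neq M$. So $d/dt$ preserves the first integrals which are regular at $m$, see \eqref{ddt}. Invert the series $t=\sum_{i\geq1}t_i\tau^i$ over $\K((s))$, obtaining $\tau=\sum_{i\geq1}k_it^i$. For $i<p$, the coefficient $k_i$ is the expansion at $w$ of
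$$\frac1{i!}\,\frac{d^i\tau}{dt^i}\Big|_C.$$
By \eqref{pth} this is the $p$-th power of a function on $C$ which is regular away from $w$. So, by Result \ref{weierstrass}, $-\ord k_i$ is not of the form $iq+j$ with $i<j<q$.

Put $\epsilon_i=t_i/t_1$. We claim that $\ord\epsilon_i\geq-2(i-1)$ for all $i\geq2$. We know that $\ord\epsilon_i\geq1-q$, which settles the case $i\geq p$. For $2\leq i<p$ we use induction. The formula for the inverse of a series gives
$$t_1^i\,k_i=-\epsilon_i+R_i,$$
where $R_i$ is an integral combination of products $\epsilon_{i_1}\cdots\epsilon_{i_k}$ with $2\leq i_j<i$ and $\sum(i_j-1)=i-1$. So $\ord R_i\geq-2(i-1)$. If $\ord\epsilon_i=-j$ with $j>2(i-1)$, then $-\ord k_i=iq+j$ with $i\leq2(i-1)<j<q$, a contradiction. This proves the claim. Hence
$$\ord t_i\geq\max\{q-2i+2,\;1\}\qquad\text{for all } i\geq1.$$

Give $\zeta$ weight $1$ and $\xi$ weight $q+1$, so that $\tau$ and $s$ both have weight $q$. The term $t_i\tau^{i-2}$ has weight at least $q\max\{q-i,\,i-1\}\geq q(q-1)/2$. By Lemma \ref{simple},
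$$\wt\omega\geq\frac{q(q-1)}2-3\geq\frac{q^2}3.$$
By Lemma \ref{base}, the local equation of a member of $y$ lies in the ideal $(\xi,\zeta^{q+1})$, so it has weight at least $q+1$. The assertion follows from Result \ref{local}.
\end{proof}

\begin{prop}\label{nonzero}
If $\omega\neq0$, then $N_g\leq41L^2$.
\end{prop}
\begin{proof}
Let $N'$ and $N''$ be the numbers of good curves with centre off and on the curve, respectively. Intersect $\dv(\omega)$ with a general member of $z$. By Lemmas \ref{centre} and \ref{simple},
$$N'(q+1)(q-3)\leq Z\cdot K_S\leq16q^2L^2,$$
so $N'\leq17L^2$. Intersecting with a general member of $y$ and using Lemma \ref{gap}, we get $N''q^2/3\leq Y\cdot K_S\leq8q^2L^2$, so $N''\leq24L^2$.
\end{proof}

\section{The case $\omega=0$}

In this case $\kappa$ descends along Frobenius. This yields a divisor of very small degree, which takes the place of $\dv(\omega)$. Let $D_g$ be the sum of the good curves. We may assume $N_g\geq8L^2$.

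\begin{lem}\label{Gamma}
There is an effective divisor $\Gamma$, containing no good curve, such that:
\begin{enumerate}
\item $\Gamma\cdot L\leq9L^2$ and $\Gamma\cdot Y\leq5q^2L^2$;
\item $\Gamma|_C\leq q\,\dv(y|_C)$ on every good curve $C$;
\item $\Gamma\cdot D_g\geq N_gq^2/2$.
\end{enumerate}
\end{lem}
\begin{proof}
The section $\kappa$ has finitely many zeros, so it spans a saturated subsheaf $\sO_S(L-Z)$ of $\cP^\vee=(V/\cS)^{(q)}$. This subsheaf is horizontal, as $\kappa\times d\kappa=0$. By Result \ref{cartier} it is the Frobenius pull-back of a subsheaf $\sO_S(-T)\subset V/\cS$. Here $qT=Z-L$, so $T\cdot L\leq8L^2$. The composition
$$\sO_S(-T)\longrightarrow V/\cS\longrightarrow V/\cP=(\cS^{(q)})^\vee\cong\cS^{(q)}(qL)$$
is a section $g$ of $\cS^{(q)}(qL+T)$.

Let $C=C_P$ be good, and let $\tilde w\in P^\perp$ be a rational lift of its centre. The form $v\mapsto v\cdot\tilde w^{(q)}$ kills $\ker\kappa|_C$ and does not vanish identically on $\cP|_C$. So the subbundle $\sO_S(-T)|_C$ of $V/\cS$ is generically spanned by $\tilde w$. As a section of this subbundle, $\tilde w$ has no zero if $w\notin C$, and a single simple zero at $w$ if $w\in C$. As a form on $\cS^{(q)}$, it kills $P^{(q)}$ and takes the value $w\cdot x^{(q)}=\ell^q$ on $x^{(q)}$. Therefore $g|_C$ is a non-zero multiple of $P^{(q)}$, and
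\begin{equation}\label{divg}
\dv(g|_C)=q\Lambda\quad\text{or}\quad\dv(g|_C)=q\Lambda-w.
\end{equation}

Let $\Gamma$ be the largest divisor on which $g$ vanishes. Then 2 follows from \eqref{divg} and Lemma \ref{base}. Dividing $g$ by the equation of $\Gamma$, we get a point field of level $q$ and class $Y'=qL+T-\Gamma$, which fixes all good curves. By Lemma \ref{fields}, $Y'\cdot L\geq q\sigma\geq(q-1)L^2$, and so $\Gamma\cdot L\leq9L^2$. The classes $Y$, $Y'$ and $Z$ are nef, so Result \ref{hodge} gives
$$\Gamma\cdot Y\leq q\,Y\cdot L+\frac{Y\cdot Z}{q}\leq4q^2L^2+64qL^2\leq5q^2L^2.$$
Finally $Y'\cdot L\leq2qL^2$, whence $Y'\cdot D_g\leq Y'^2\leq4q^2L^2$ by Lemma \ref{fields}. The divisors in \eqref{divg} have degree at least $q^2$. Thus $\Gamma\cdot D_g\geq N_gq^2-4q^2L^2\geq N_gq^2/2$.
\end{proof}

\begin{prop}\label{zero}
If $\omega=0$, then $N_g\leq18000L^2$.
\end{prop}
\begin{proof}
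Put $\varepsilon=1/900$ and write $\Gamma=\sum n_i\Gamma_i$, with distinct irreducible curves $\Gamma_i$. Let $\Gamma'$ be the sum of the terms with $n_i<\varepsilon q$, and let $\Gamma''=\Gamma-\Gamma'$.

We first show that $\Gamma'\cdot D_g$ is small. By adjunction, $\Gamma_i^2\geq-2-K_S\cdot\Gamma_i\geq-2q\,\Gamma_i\cdot L$. Hence
$$\Gamma'^2\geq-2\varepsilon q^2\,\Gamma'\cdot L\geq-18\varepsilon q^2L^2.$$
In the notation of Result \ref{hodge},
$$-(\Gamma'^\circ)^2\leq(18\varepsilon q^2+81)L^2$$
and
$$-(D_g^\circ)^2=N_g(q^2-1)+\frac{N_g^2(q+1)^2}{L^2}\leq\frac{2N_g^2(q+1)^2}{L^2}.$$
Therefore
$$\Gamma'\cdot D_g\leq N_g(q+1)\Big(9+\sqrt{36\varepsilon q^2+162}\Big)\leq N_g(q+1)\Big(\frac q5+22\Big)\leq\frac{N_gq^2}4.$$
By 3 of Lemma \ref{Gamma}, it follows that $\Gamma''\cdot D_g\geq N_gq^2/4$.

Let $G$ be a general member of $y$. Suppose that a component $\Gamma_i$ of $\Gamma''$ meets a good curve $C$ at $m$, and denote by $I_m$ the intersection multiplicity at $m$. By 2 of Lemma \ref{Gamma}, $n_iI_m(\Gamma_i,C)\leq q\,I_m(G,C)$. So $I_m(G,C)\geq\varepsilon I_m(\Gamma_i,C)$, and Result \ref{local} gives
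$$I_m(G,\Gamma_i)\geq\min\{I_m(G,C),\,I_m(\Gamma_i,C)\}\geq\varepsilon I_m(\Gamma_i,C).$$
Since the good curves are pairwise disjoint, we may add these inequalities, obtaining
$$5q^2L^2\geq Y\cdot\Gamma''\geq\varepsilon\,\Gamma''\cdot D_g\geq\varepsilon N_gq^2/4.$$
Thus $N_g\leq20L^2/\varepsilon=18000L^2$.
\end{proof}

By \eqref{bad} and Propositions \ref{reduction}, \ref{nonzero} and \ref{zero}, we have $N\leq18203(q/p)L^2$ in all cases. Since $L^2<1.01\,q^4$, we have proved the following.

\begin{thm}\label{four}
A partial ovoid of $H(4,q^2)$ has at most $20000\,q^5/p$ points.
\end{thm}

\chapter{Partial ovoids and tangent-sets of $H(n,q^2)$}\label{ch4}

In this chapter there is no restriction on the size of $p$.

\section{Proof of Theorems \ref{upper} and \ref{order}}

The passage to higher rank is the usual counting argument, see \cite{BKMS}.

\begin{lem}\label{step}
Let $N_n$ be the largest size of a partial ovoid of $H(2n,q^2)$, $n\geq2$. Then $N_{n+1}-1\leq q^2(N_n-1)$.
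\end{lem}
\begin{proof}
Let $\cO$ be a partial ovoid of $H(2n+2,q^2)$, let $P_0\in\cO$, and let $v$ be the number of points of $H(2n,q^2)$. There are $q^2v$ points $R\neq P_0$ collinear with $P_0$, and each other point of $\cO$ is collinear with $v$ of them. The points of $\cO\cap R^\perp$ project injectively from $R$ onto a partial ovoid of $H(2n,q^2)$. Hence $(|\cO|-1)v\leq q^2v(N_n-1)$.
\end{proof}

Theorem \ref{upper} follows from Theorem \ref{four} and Lemma \ref{step}.

The lower bound combines two known ideas. One is the correspondence between locally Hermitian partial ovoids and partial ovoids of quadrics \cite{Siciliano}. The other is the reduction modulo $p$ of a positive definite integral form, used for ovoids in \cite{CKW}.

\begin{prop}\label{lower}
With $p$, $n$ and $d$ as in Theorem \ref{order}, the space $H(n,p^2)$ has a partial ovoid with at least $p^n/((2n-2)^{n-1}\sqrt d)$ points.
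\end{prop}
\begin{proof}
Let $H(n,p^2)$ have equation $X_0X_n^p+X_0^pX_n+Q(X_1,\dots,X_{n-1})=0$, where $Q(u)=\sum u_i^{p+1}$. Since $F_{p^2}=F_p(\sqrt{-d_p})$, the quadratic form $Q$ on $F_{p^2}^{\,n-1}\cong F_p^{\,2n-2}$ has determinant $d_p^{\,n-1}$ up to squares. So, in suitable coordinates over $F_p$,
$$Q=a_1^2+\dots+a_{2n-3}^2+d\,a_{2n-2}^2.$$
Put $R=\sqrt{p/(2n-2)}$. Let $A$ be the set of vectors with integer coordinates $0\leq a_i<R$ for $i\leq2n-3$ and $0\leq a_{2n-2}<R/\sqrt d$. Then $|A|\geq R^{2n-2}/\sqrt d$. For distinct $u,u'\in A$ the integer $Q(u-u')$ lies strictly between $0$ and $p$.

Consider the $p|A|$ points $(1,u,t)$ with $u\in A$ and $t+t^p+Q(u)=0$. The Hermitian product of $(1,u,t)$ and $(1,u',t')$ has trace $-Q(u-u')$, and it equals $t-t'$ if $u=u'$. So no two of these points are collinear.
\end{proof}

For $n$ odd, a partial ovoid of $H(n,p^2)$ has at most $p^n+1$ points. Hence Theorem \ref{order} follows from Theorem \ref{upper} and Proposition \ref{lower}.

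\begin{remark}
For $p\equiv1\pmod4$, the number $d_p$ is the least quadratic non-residue. By Dirichlet's theorem, the density of the primes with $d_p>k$ tends to $0$ as $k$ grows. Vinogradov's conjecture $d_p=p^{o(1)}$ gives $|\cO|=p^{n-o(1)}$ in Theorem \ref{order} for all primes. That conjecture is a consequence of the zero-free half-plane announced in \cite{OpenAI}, on which none of our results depends.
\end{remark}

\section{Tangent-sets of $H(2n-1,q^2)$}

A \textit{tangent-set} of $H(2n-1,q^2)$ is a set of points of $PG(2n-1,q^2)$, no two of which lie on a line tangent to or contained in the variety. By \cite{CDPS}, see also \cite[Section 3.2]{Smaldore}, a tangent-set $\cT$ with $k$ points on the variety yields a partial ovoid of $H(2n,q^2)$ of size $(q+1)(|\cT|-k)+k$.

\begin{cor}
A tangent-set of $H(2n-1,q^2)$, $n\geq2$, has at most $20002\,q^{2n}/p$ points. For every odd prime $p$, the largest size of a tangent-set of $H(2n-1,p^2)$ lies between $p^{2n-1}/(4n-4)^{2n-2}$ and $20002\,p^{2n-1}$.
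\end{cor}
\begin{proof}
The $k$ points on the variety form a partial ovoid, so $k\leq q^{2n-1}+1$. By Theorem \ref{upper}, $|\cT|-k\leq20000\,q^{2n}/p$. Conversely, every partial ovoid of $H(2n-1,p^2)$ is a tangent-set, and Proposition \ref{lower} applies with $d=1$.
\end{proof}

For non-prime $q$, the factor $q/p$ enters only through Proposition \ref{reduction}. The examples of size $q^4+1$ in characteristic $2$ and $3$ suggest the following question.

\begin{prob}
Is there an absolute constant $c$ such that every partial ovoid of $H(4,q^2)$ has at most $cq^4$ points, for all prime powers $q$?
\end{prob}

\appendix
\chapter{Algebraic curves and surfaces}\label{apA}

\section{Intersection numbers}

\begin{res}[\textbf{Hodge Index Theorem}]\label{hodge}\cite[Chapter V.1]{AG}
If $A,B$ are divisor classes on a smooth projective surface and $A^2>0$, then $(A\cdot B)^2\geq A^2B^2$. Let $L$ be ample and put $A^\circ=A-\frac{A\cdot L}{L^2}L$. Then $(A^\circ)^2\leq0$ and
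$$\Big|A\cdot B-\frac{(A\cdot L)(B\cdot L)}{L^2}\Big|\leq\sqrt{(A^\circ)^2(B^\circ)^2}.$$
In particular, two classes of positive square and positive degree have positive product, and nef classes satisfy $0\leq A\cdot B\leq2(A\cdot L)(B\cdot L)/L^2$.
\end{res}

For $f,g\in\K[[\xi,\zeta]]$ put $I(f,g)=\dim\K[[\xi,\zeta]]/(f,g)$. Given weights for the variables, let $\wt f$ be the least weight of a monomial of $f$.

\begin{res}\label{local}
We have $I(f,g)\geq\min\{I(f,\xi),I(g,\xi)\}$. If $\zeta$ has weight $1$ and $\xi$ has integral weight $k\geq1$, then $I(f,g)\geq\wt f\cdot\wt g/k$.
\end{res}
\begin{proof}
If $j$ is the minimum, then $(f,g)\subseteq(\xi,\zeta^j)$. For the second part, the substitution $\xi\mapsto\xi^k$ multiplies $I(f,g)$ by $k$ and turns weights into multiplicities. An intersection number is at least the product of the multiplicities.
\end{proof}

\section{Frobenius descent and plane curves}

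\begin{res}[\textbf{Cartier descent}]\label{cartier}\cite[Theorem 5.1]{Katz}
Let $\cE$ be a vector bundle on a smooth variety over $\K$. A saturated horizontal subsheaf of $\cE^{(p)}$ is the Frobenius pull-back of a saturated subsheaf of $\cE$.
\end{res}

The next statement consists of the first cases of M. Noether's bound for linear series on plane curves.

\begin{res}\label{noether}\cite[Theorem 2.1]{Hartshorne}
Let $C$ be a smooth plane curve of degree $k\geq5$. A non-constant rational function on $C$ has at least $k-1$ poles. A line bundle $\cL$ on $C$ without base points, with $h^0(\cL)\geq3$ and $\deg\cL\leq2k-4$, is isomorphic to $\sO_C(1)$.
\end{res}

\begin{res}\label{weierstrass}\cite{HKT}
The Weierstrass semigroup of the Hermitian curve at an $F_{q^2}$-rational point is generated by $q$ and $q+1$. In particular, it contains no integer $iq+j$ with $0\leq i<j<q$.
\end{res}

\end{document}
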